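\documentclass[12pt]{amsart}

\title{The Legendrian closure of a positive braid is a link invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}

\begin{document}

\begin{abstract}
We prove that two prime positive braids with smoothly isotopic closures have Legendrian isotopic closures. As an application, the link type of a prime positive braid determines its linking graph, up to quiver mutations and a reversal of all edges.
\end{abstract}

\maketitle

\section{Introduction}

A positive braid word $\beta$ gives rise to a fibred link, to a Legendrian link $\Lambda_\beta$ known as its rainbow closure, and to a cluster algebra. The combinatorics common to all three is the linking graph, an oriented plane graph with one vertex for each brick of the braid diagram. Baader, Lewark and Liechti showed that the linking graph of a prime word determines the link, and asked which moves relate checkerboard graphs with the same link~\cite{BLL}. Behind this question lies a basic difficulty. Markov's theorem connects two positive words with the same closure only through braids that need not be positive, and along the way the Legendrian link, the graph and the algebra all cease to be defined. Our main result says that the Legendrian link is nevertheless the same at both ends.

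\begin{theorem}\label{legthm}
If two prime positive braid words $\beta$ and $\beta'$ have isotopic closures, as oriented links, then $\Lambda_\beta$ and $\Lambda_{\beta'}$ are Legendrian isotopic.
\end{theorem}

The two words may have different numbers of strands. The transverse version of Theorem~\ref{legthm} is due to Etnyre and Van Horn-Morris~\cite{EV}. It yields a Legendrian isotopy only after stabilisations, and these destroy augmentations and Lagrangian fillings. The Legendrian statement was known for torus knots and links~\cite{EH,DET} and for certain iterated cables, notably the links of singularities~\cite[Proposition~2.2]{Ca1}. Those proofs rest on Seifert fibrations. To our knowledge, no general result was available for hyperbolic links.

By Theorem~\ref{legthm}, every Legendrian invariant of $\Lambda_\beta$, such as its contact homology or its set of exact Lagrangian fillings, depends only on the smooth link. We use this to compare linking graphs, which we regard as quivers. Write $-\Gamma$ for the graph $\Gamma$ with all edges reversed.

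\begin{theorem}\label{mutthm}
Let $\Gamma$ and $\Gamma'$ be the linking graphs of two prime positive braid words with isotopic closures. Then $\Gamma'$ is obtained from $\Gamma$ or from $-\Gamma$ by a sequence of quiver mutations.
\end{theorem}

Fomin, Pylyavskyy, Shustin and Thurston obtained mutation equivalence for words that are connected by braid relations, cyclic shifts and Markov moves through \emph{positive} words. They conjectured that such a connection exists for the braids of algebraic divides~\cite{FPST}. Theorem~\ref{mutthm} needs neither that hypothesis nor algebraicity. In the opposite direction, Casals recently recovered the torsion part of the Alexander module from the mutation class~\cite{Ca2}. The link itself cannot be recovered, since there are distinct mutant knots whose linking graphs are orientations of the same tree~\cite{BLL}.

The proof of Theorem~\ref{legthm} does not manipulate braid words. We add Legendrian arcs to $\Lambda_\beta$ until the resulting graph determines the contact structure, and then find the same graph attached to $\Lambda_{\beta'}$. The arcs are found as geodesics. Indeed, the link exterior is a Legendrian surgery on the unit tangent bundle of the fibre surface, a description in the spirit of the Lagrangian skeleta of~\cite{STW,Ca1}. We show that the way in which geodesic arcs are knotted in this manifold depends only on the monodromy. The idea of recording orbits by their endpoints in the universal cover of the circle at infinity comes from the theory of skew Anosov flows~\cite{Bar,Th}.

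The next section introduces the Legendrian graph, and Section~\ref{sec:model} constructs its geodesic model. In Section~\ref{sec:drift}, we show that the monodromy rotates all curves without bound. Section~\ref{sec:layers} contains the core of the argument, and Section~\ref{sec:proof} assembles the proof of Theorem~\ref{legthm}. Theorem~\ref{mutthm} is deduced in Section~\ref{sec:mut}. We close with some problems.

\section{Fronts, fibre surfaces and ribbons}\label{sec:fronts}

We work in $(\R^3,\ker(dz-y\,dx))\subset S^3$ and view fronts from $y=-\infty$, so that the descending strand at a crossing is the overstrand. Let $\beta=\sigma_{i_1}\cdots\sigma_{i_\ell}\in B_n$. The front of $\Lambda_\beta$ has $n$ strands at heights $1,\ldots,n$, oriented to the right and closed by nested arcs above the braid. The $j$-th crossing lies between the heights $i_j$ and $i_j+1$; we say that it lies in \emph{column} $i_j$. A \emph{brick} is the region between two consecutive crossings of a column.

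We call $\beta$ prime if its closure is non-split and prime. Its linking graph is then connected~\cite{BLL}. If a generator occurs only once in a prime word, then so does $\sigma_1$ or $\sigma_{n-1}$, and a Markov move removes it without changing the Legendrian type or the linking graph. We therefore assume that each generator occurs at least twice. Setting aside the unknot and the Hopf link, for which only one word remains, we also assume that there are at least two bricks.

\subsection{The fibre surface}
The fibre surface $\Sigma$ consists of $n$ discs and $\ell$ half-twisted bands. The $i$-th disc leaves the strand at height $i$ in the direction $+y$ and passes behind the diagram to reach its closing arc. Near the braid, the positive side of each disc faces $+z$. The positive side of a band faces $+x$ in its middle. The \emph{co-core} $c_j$ of the $j$-th band is the segment parallel to the $y$-axis that runs from the overstrand to the understrand.

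The co-cores cut $\Sigma$ into discs $D_1,\ldots,D_n$. Seen from its positive side, $D_i$ is a rectangle with some half-discs removed along its bottom side. These half-discs are bounded by the co-cores of the columns $i$ and $i-1$, in the order of the word. Those of column $i$ run from right to left, and those of column $i-1$ from left to right.

For consecutive crossings $j<j'$ of column $i$, the \emph{brick curve} runs in $D_i$ from $c_j$ to $c_{j'}$ and returns in $D_{i+1}$. Number the brick curves $\gamma_1,\ldots,\gamma_m$, taking the columns from top to bottom and each column from right to left. The surface $\Sigma$ is a Murasugi sum of its columns, and each column is a plumbing of positive Hopf bands. By our description of the positive sides, the summand with the smaller number always lies on the positive side. Hence the monodromy is
\[
\varphi=T_m\cdots T_1,
\]
where $T_k$ is the right-handed Dehn twist along $\gamma_k$ and $T_1$ acts first; see~\cite{Sta,BLL}.

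The brick between $j$ and $j'$ is a product disc in the complement of $\Sigma$. It meets the positive side in an arc $R^-\subset D_i$ enclosing the co-cores $c_r$ of $D_i$ with $j\le r<j'$. It meets the negative side in an arc $R^+\subset D_{i+1}$ enclosing the co-cores of $D_{i+1}$ with $j<r\le j'$. Thus
\begin{equation}\label{eq:product}
\varphi(R^-)=R^+,
\end{equation}
once the endpoints have been slid along the understrands of the crossings $j$ and $j'$. Since $\Sigma$ is unchanged by a cyclic shift of the word, \eqref{eq:product} also holds for the last and the first crossing of a column, with indices read cyclically.

\subsection{A Legendrian graph}
Between any two consecutive co-cores of $D_i$, add a \emph{vertical arc} from the bottom side to the top side. We realise it as a Legendrian arc that starts in the direction $+y$, climbs steeply behind the diagram, and returns in the direction $-y$ to the closing arc. Let $G_\beta\subset\Sigma$ be the Legendrian graph formed by $\Lambda_\beta$, the co-cores and the vertical arcs.

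A \emph{ribbon} of a Legendrian graph is a thin surface tangent to the contact planes along the graph. It determines the contact structure on a standard neighbourhood, whose boundary is convex and divided by the boundary of the ribbon~\cite{Gi}. The ribbon of $G_\beta$ is tangent to $\Sigma$ at the vertices. Its twisting relative to $\Sigma$ is read off from the front:
\begin{itemize}
\item[(a)] it is $-\frac12$ along each co-core and each vertical arc;
\item[(b)] it is $-\frac12$ at each cusp;
\item[(c)] at a crossing, it is $0$ along the overstrand, and $+\frac12$ along the understrand both before and after the end of the co-core.
\end{itemize}
There is no other twisting. In the exterior of $G_\beta$, each brick is a disc whose boundary meets the dividing set twice, namely at its left and right corners.

The following lemma is the usual uniqueness argument for contact cell decompositions.

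\begin{lemma}\label{lem:rigid}
Let $G$ and $G'$ be connected Legendrian graphs in two contact three-spheres, with tight exteriors $H$ and $H'$. Let $h$ be a contactomorphism between their standard neighbourhoods. Suppose that $H$ is cut into a ball by disjoint discs whose boundaries meet the dividing set twice, and that $h$ maps these boundaries to curves that are null-homotopic in $H'$. Then there is a contactomorphism of the spheres that agrees with $h$ near $G$.
\end{lemma}

\begin{proof}
By Dehn's lemma, the image curves bound disjoint discs, which cut $H'$ into a ball. So $h$ extends to a diffeomorphism. Make the boundaries of the discs Legendrian and the discs convex. By tightness, each disc is divided by a single arc, so Giroux flexibility makes $h$ a contactomorphism near the discs~\cite{Gi,Ho}. The remaining ball has a unique tight contact structure relative to its boundary~\cite{El}.
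\end{proof}

\section{A geodesic model}\label{sec:model}

Give the interior of $\Sigma$ a complete hyperbolic metric with funnels, having $\partial\Sigma$ as its ideal boundary. A geodesic that runs into a funnel then meets $\partial\Sigma$ orthogonally. We call a geodesic an \emph{arc} if both of its ends lie on $\partial\Sigma$ and it is essential.

Let $U$ be the circle bundle of oriented tangent directions of $\Sigma$. It carries the tautological contact structure, which is positive when the fibres are oriented \emph{clockwise}. Every oriented immersed curve lifts to a Legendrian curve, whose contact framing is given by the fibre direction. The boundary of $U$ is convex, and is divided by the inward and outward normal directions.

Straighten the brick curves to geodesics, and let $N_\beta$ be the result of Legendrian surgery on their lifts, performed in very thin tubes. This manifold is tight, since it embeds in a Legendrian surgery on the unit tangent bundle of a closed surface, which is Stein fillable. Fill each boundary torus with a standard neighbourhood of a Legendrian knot, the fibres being meridians. This gives a closed contact manifold $S_\beta$ containing a Legendrian link $L_\beta$, which we orient like $\partial\Sigma$.

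The lift of an oriented geodesic arc ends on the dividing set. So it extends radially to a Legendrian arc with ends on $L_\beta$. Straighten the co-cores and the vertical arcs, keeping their endpoints, and let $G^{\mathrm{geo}}_\beta$ be the union of $L_\beta$ with their extended lifts.

\begin{proposition}\label{prop:model}
There is a contactomorphism $S_\beta\to S^3$ that maps $L_\beta$ to $\Lambda_\beta$ and $G^{\mathrm{geo}}_\beta$ to $G_\beta$. The exterior of this graph is cut into a ball by discs whose boundaries meet the dividing set twice.
\end{proposition}

\begin{proof}
After straightening, the $D_i$ are convex. So $D_i$ carries an upward pointing vector field $V$ that is tangent to the vertical arcs and transverse to all geodesic segments joining two co-cores. Close to each co-core, rotate $V$ until it is positively tangent to the co-core. The rotation is anticlockwise for column $i$ and clockwise for column $i-1$. These fields fit together to form a section $V$ of $U$, which contains the lifts of all co-cores and vertical arcs.

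Let $\theta$ be the clockwise angle from $V$. Away from the co-cores, the brick curves of column $i$ cross $D_i$ from left to right, with $\theta\in(0,\pi)$. Those of column $i-1$ cross it from right to left, with $\theta\in(\pi,2\pi)$. The rotation of $V$ was chosen so that $\theta\in(0,2\pi)$ near the co-cores as well.

Two consecutive brick curves of a column intersect once, and there the right one has the smaller angle. Indeed, in $D_i$ it is leaving their common co-core while the left one is approaching it, and in $D_{i+1}$ it is the other way round. So at every intersection of brick curves, the curve with the smaller number has the smaller angle. We can therefore choose a fibre coordinate $t\in\R/\Z$ that vanishes on $V$ and takes a constant value $t_k$ on the lift of $\gamma_k$, where $0<t_1<\dots<t_m<1$.

The contact framing of this lift is the framing by its level. Hence the levels of $t$ are the pages of an open book on $S_\beta$ with monodromy $T_m\cdots T_1$. This gives an orientation-preserving diffeomorphism $S_\beta\to S^3$ that is the identity on $\Sigma$ and so matches the two graphs.

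Next, we compare the ribbons. Along a lifted arc in $N_\beta$, the contact planes are perpendicular to the page. Inside the solid torus at either end, they make a left-handed quarter turn between the direction of $L_\beta$ and that of the meridian. This gives (a). Along $L_\beta$, the twisting is the change of $\delta/2\pi$, where $\delta$ is the anticlockwise angle from the tangent of $\partial\Sigma$ to $V$. This angle drops by $\pi$ along the left and along the right side of each rectangle. It has no net change at the initial point of a co-core, and it increases by $\pi$ both before and after the terminal point. This gives (b) and (c). So we may assume that the diffeomorphism is a contactomorphism near the graph.

The graph cuts $\Sigma$ into polygons, each lying above one co-core. In the model, the sign of a point on the boundary of the exterior records whether the left normal of the corresponding direction points into the exterior. So the boundary of a polygon crosses the dividing set where $V$ switches between running clockwise and anticlockwise along it. This happens twice, because $V$ points upwards on both lateral sides and runs in one direction along the bottom. Cutting along the polygons leaves the exterior of $\Sigma$, which the bricks cut into a ball. Now apply Lemma~\ref{lem:rigid}.
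\end{proof}

In both spaces, the vertices of the graph have an oriented direction along the link and an oriented direction along the arc. These orient the contact planes by a rule that does not depend on $\beta$, and the contactomorphism respects this orientation.

\section{Graded curves and the monodromy}\label{sec:drift}

A \emph{grading} of an oriented immersed curve $c$ is a real lift $\theta_c$ of the clockwise angle from $V$ to its tangent. Graded curves lift to the infinite cyclic cover $W=\Sigma\times\R$ of $U$ that is determined by $V$. We write $c[s]$ for the curve with grading $\theta_c+s\pi$, with reversed orientation if $s$ is odd. At a transverse intersection, the \emph{degree} of $c$ over $c'$ is $\lfloor(\theta_c-\theta_{c'})/\pi\rfloor$. The \emph{class} of a graded curve is its regular homotopy class, with fixed ends in the case of an arc.

The brick curves never point in the direction of $V$, so they have winding number zero. Their Dehn twists thus act on graded curves, without changing gradings outside their supports. Define
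\[
\Phi(c)=\varphi^{-1}(c)[2].
\]
The next lemma is where the structure of a braid, as opposed to a general product of Dehn twists, enters a second time.

\begin{lemma}\label{lem:drift}
Let $\gamma$ be a graded closed geodesic. As $k\to\pm\infty$, the grading of the geodesic in the class $\Phi^k(\gamma)$ tends uniformly to $\pm\infty$.
\end{lemma}

\begin{proof}
Grade the co-cores by $\theta=0$, and define $c_r$ for all $r\in\Z$ by $c_{r-\ell}=c_r[2]$. Let $\bar c_r$ be a co-core of $D_i$, run from left to right and graded so that its clockwise angle from the upward direction lies between $0$ and $\pi$. Then $\bar c_r=c_r[1]$ in column $i$, and $\bar c_r=c_r$ in column $i-1$. We use these formulae for all $r\in\Z$.

A graded geodesic segment in $D_i$ that joins $\bar c_r$ and $\bar c_{r'}$, with $r<r'<r+\ell$, has degree one greater over $\bar c_{r'}$ than over $\bar c_r$. Grade the arcs $R^\pm$ of~\eqref{eq:product} like the curves $\bar c_r$ that they enclose. A segment from an enclosed co-core to one that is not enclosed then has the same degree over $R^\pm$ as over the enclosed $\bar c_r$. When we slide the initial point of $R^-$ to that of $R^+$, the angle $\theta$ of the inward normal increases by $2\pi$, by (c). So the graded form of~\eqref{eq:product} reads
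\[
\Phi(R^+)=R^-.
\]

Suppose that a graded closed geodesic $c$ has an intersection of degree $d$ over $c_{j'}$. Let $i$ be the column of $j'$, and $j<j'$ the preceding crossing of that column. Follow $c$ into $D_{i+1}$. If it next meets a co-core $c_r$ enclosed by $R^+$, then $r<j'$, this co-core lies in column $i+1$, and the degree over $c_r$ is $d$. Otherwise, $c$ crosses $R^+$ with degree $d$. Then the geodesic $\Phi(c)$ crosses $R^-$ with degree $d$, and so it crosses some $c_r$ with $j\le r<j'$ with degree $d$ or $d+1$. In either case, $c$ or $\Phi(c)$ has degree at least $d$ over some $c_r$ with $r<j'$.

We iterate this step. It cannot stay with the same curve forever, since that curve has bounded degrees over $c_1,\ldots,c_\ell$. So $\Phi^k(c)$ has degree at least $d$ over some $c_r$ with $r\le j'-k$. Writing $M(c)$ for the largest degree of $c$ over $c_1,\ldots,c_\ell$, we obtain
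\[
M(\Phi^k(c))\ge M(c)+2k/\ell-2\qquad(k\ge0).
\]
For $c=\Phi^{-k}(\gamma)$, this shows that $M(\Phi^{-k}(\gamma))\to-\infty$.

Starting instead from $c_j$ and following $c$ into $D_i$, we find in the same way that $c$ or $\Phi^{-1}(c)$ has degree at most $d$ over some $c_r$ with $r>j$. Hence the smallest degree of $\Phi^k(\gamma)$ tends to $+\infty$. Finally, every closed geodesic meets a co-core, and its grading varies by a uniformly bounded amount between two consecutive co-cores.
\end{proof}

\section{Layered diagrams}\label{sec:layers}

Let $\widetilde\Sigma$ be the universal cover of $\Sigma$. Identify the universal cover of the circle at infinity, oriented clockwise, with $\R$. A graded direction at a point of $\widetilde\Sigma$ determines a backward and a forward endpoint $a,b\in\R$, with $a<b<a+1$. Both are strictly increasing functions of $\theta$, and both are constant along graded geodesics. By straightening, we define $a(\tilde c)$ and $b(\tilde c)$ for any embedded lift $\tilde c$ of an essential graded curve or arc.

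\begin{definition}
A \emph{diagram} is a finite family of essential graded curves and arcs in $\Sigma$ with embedded lifts to $\widetilde\Sigma$, each equipped with a real height function. It is \emph{layered} if, whenever two lifts pass through a common point, the one with the larger value of $b$ is strictly higher there, and their values of $b$ are distinct.
\end{definition}

The heights place a diagram in $\Sigma\times\R$, and we frame it by the vertical direction. The basic example is a family of graded geodesics, with heights given by their lifts to $W$. In general, heights need not be related to gradings.

\begin{lemma}\label{lem:isotopy}
Consider two finite families of lifted arcs in $\widetilde\Sigma\times\R$, taken from two layered diagrams. Suppose that corresponding arcs have the same endpoints and the same value of $b$, and that different arcs of a family have different values of $b$. Then the two families are isotopic as framed tangles, relative to the boundary.
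\end{lemma}

\begin{proof}
Isotope the projection of each arc to that of its partner, disregarding the other arcs. At every moment, the height functions with the prescribed boundary values that satisfy the layering condition form an open convex set. It is non-empty: away from the endpoints, one may use constant heights ordered like $b$. So the heights can be chosen continuously.
\end{proof}

\begin{lemma}\label{lem:twist}
Let $\gamma$ be a simple closed curve of constant height in a layered diagram. Suppose that the other members cross a thin annulus around $\gamma$ in disjoint transverse segments. Delete $\gamma$, and apply $T_\gamma^{-1}$ to the segments that pass over it.
\begin{enumerate}
\item[(i)] The new diagram is layered.
\item[(ii)] The new class of an arc depends only on its old class and on the class of $\gamma$. This defines a permutation $\pi_\gamma$ of the classes of essential graded arcs with given endpoints.
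\item[(iii)] The permutation $\pi_\gamma$ fixes the class of an arc whose geodesic has only negative degrees over the geodesic of $\gamma$.
\end{enumerate}
The same holds for $T_\gamma$ and the segments that pass under $\gamma$, with non-negative degrees in {\rm(iii)}.
\end{lemma}

\begin{proof}
The lifts of the annulus cut $\widetilde\Sigma$ into regions. Fix a region $R$. For a set $S$ of lifts of $\gamma$, let $T_S$ be the homeomorphism of $\widetilde\Sigma$ that is the identity on $R$, covers $T_\gamma^{-1}$ on the annuli of $S$, and is locally a deck transformation elsewhere. It is a quasi-isometry, so it induces an increasing homeomorphism of $\R$, normalised to fix the ideal points of $R$. Since $\gamma$ is graded, this is compatible with the action on gradings. The value $T_S(b)$ depends only on those members of $S$ that separate $R$ from the ideal point of $b$.

Put $S(b)=\{\tilde\gamma: b(\tilde\gamma)<b\}$. Let $\tilde c$ be a lift that meets $R$, and let $b=b(\tilde c)$. By the layering condition, $\tilde c$ passes over a lift $\tilde\gamma$ at all their intersections if $\tilde\gamma\in S(b)$, and under it at all their intersections otherwise. So the corresponding lift of the new curve is $T_{S(b)}(\tilde c)$. It is embedded and essential, and its forward endpoint is
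\[
E(b)=T_{S(b)}(b).
\]

We claim that $E$ is strictly increasing. Let $b<b'$, and consider the lifts $\tilde\gamma\in S(b')\setminus S(b)$ that separate $R$ from both ideal points. If there are none, then one set $S$ computes both $E(b)$ and $E(b')$, and we are done. Otherwise, let $\tilde\gamma$ be the one closest to $R$, so that $b<b(\tilde\gamma)<b'$. The twists between $R$ and $\tilde\gamma$ are the same for $b$ and $b'$. The twists along $\tilde\gamma$ and beyond it fix $b(\tilde\gamma)$. So the inequality is preserved, which proves the claim.

Now take two new lifts through a common point. If this point lies in a region $R$, they come from two old lifts through that point, with the same heights. If it lies in an annulus, let $R$ be an adjacent region. The two lifts then come from old lifts that meet $R$, one passing under the core of the annulus and the other over it. In both cases the higher lift had the larger value of $b$, and by the claim it still does. This proves (i).

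For an arc, let $R$ be the region containing its initial point. For a lift $\tilde\gamma$ that separates its endpoints, the conditions $b(\tilde\gamma)<b$ and $a(\tilde\gamma)<a$ are equivalent: each says that the geodesic of the arc has non-negative degree over that of $\tilde\gamma$. So the new endpoints are $(a,T_S(b))$, where $S=\{\tilde\gamma:a(\tilde\gamma)<a\}$ does not depend on $b$. The map $T_S$ is bijective and is a deck transformation on each region. This proves (ii) and (iii). The second version is symmetric.
\end{proof}

Let $\overline N_\beta$ be the infinite cyclic cover of $N_\beta$. It is obtained from $W$ by cutting along the levels $t_k+j$, $j\in\Z$, and gluing a point $x$ below the level to the point $T_k(x)$ above it. Perform these surgeries one by one, in the order of their distance from level $0$. After each surgery, identify the result with $W$ again. For a positive level, do so by applying the inverse twist to everything above it. For a negative level, apply the twist to everything below it.

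In the limit, we obtain an identification $\Psi\colon\overline N_\beta\to W$. It preserves the vertical direction, and it is the identity on the boundary and at level $0$. Up to isotopy, the deck transformation becomes $(x,t)\mapsto(\varphi^{-1}(x),t+1)$, and it acts on classes of graded curves as $\Phi$. The \emph{shadow} of a graded geodesic arc $c$ is the class of the graded arc obtained by applying $\Psi$ to its lift and projecting to $\Sigma$. Thus the shadow of $c[2]$ is the image under $\Phi$ of the shadow of $c$.

\begin{proposition}\label{prop:shadow}
The map $\Psi$ can be chosen to take the lifts of any given finite set of graded geodesic arcs to a layered diagram, up to a small isotopy. Every class of essential graded arcs is the shadow of a graded geodesic with the same endpoints.
\end{proposition}

\begin{proof}
The given arcs are compact, so only finitely many surgeries affect their images. Together with the curves of these surgeries, they form a layered diagram in $W$. We perform the surgeries in turn. Each time, we put the diagram in general position and support the twist in a sufficiently thin annulus. By Lemma~\ref{lem:twist}(i), the diagram stays layered.

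The shadow of $c$ is therefore the eventual value of $\pi_r\cdots\pi_1(c)$, where $\pi_r$ is the permutation given by the $r$-th surgery curve at the time of its surgery. At that time, the curve at level $t_k+j$ lies in the class $\Phi^j(T_1^{-1}\cdots T_{k-1}^{-1}\gamma_k)$. Fix a class $c^*$ of arcs. By Lemma~\ref{lem:drift}, the geodesics of these curves lie entirely above that of $c^*$ for $j\gg0$, and entirely below it for $j\ll0$. By Lemma~\ref{lem:twist}(iii), there is an $r_0$ such that $\pi_r(c^*)=c^*$ for all $r>r_0$. The geodesic in the class $(\pi_{r_0}\cdots\pi_1)^{-1}(c^*)$ has shadow $c^*$.
\end{proof}

\section{Proof of Theorem~\ref{legthm}}\label{sec:proof}

Lemma~\ref{lem:isotopy} handles finitely many arcs at a time, whereas the universal cover contains infinitely many. The geodesic flow closes this gap.

\begin{lemma}\label{lem:finite}
Let $K\subset N_\beta$ be the union of the lifts of finitely many oriented geodesic arcs, and let $\widetilde K$ be its preimage in the universal cover $\widetilde N_\beta$. Suppose that a loop in $\widetilde N_\beta\setminus\widetilde K$ is null-homotopic in the complement of every finite set of components of $\widetilde K$. Then it is null-homotopic in $\widetilde N_\beta\setminus\widetilde K$.
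\end{lemma}

\begin{proof}
The arcs cross the funnels monotonically. So we may replace $N_\beta$ by its part $N^\circ$ over the interior of the convex core of $\Sigma$. Each brick curve intersects another one, so the surgeries take place in $N^\circ$.

Double the convex core, and perform the same surgeries, in one half only, on the unit tangent bundle of the double. They are surgeries on closed orbits of the geodesic flow, along slopes that meet the stable framing once. By Fried's construction~\cite{Fr}, the resulting closed manifold $M$ carries a topological Anosov flow that agrees with the geodesic flow away from these orbits. The universal cover of such a flow is a product $\R^2\times\R$ whose orbits are the lines $\{p\}\times\R$; see~\cite{Bar,FM}.

The tori bounding $N^\circ$ are incompressible, and their lifts cut $\widetilde M$ into pieces arranged in a tree. An orbit segment that crosses a piece joins two different boundary planes. This is clear for the half without surgeries. For the other half, it holds because shadows are essential. So no orbit returns to a piece that it has left.

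Consequently, $\widetilde N^\circ$ is an open subset of $\R^2\times\R$ that meets each line in an interval. It projects to a simply connected open set $O\subset\R^2$, and $\widetilde K$ is the preimage of a closed discrete subset $P\subset O$. The projection stays a homotopy equivalence when we remove any subset of $P$ together with its preimage. The image of our loop lies in a closed disc $\Delta\subset O$ whose boundary misses $P$. By assumption, it is null-homotopic in the complement of the finite set $P\cap\Delta$. This complement retracts onto $\Delta\setminus P$, so the loop is null-homotopic there.
\end{proof}

Now let $\beta$ and $\beta'$ have isotopic closures. Since fibre surfaces are unique, we may identify their fibre surfaces with one oriented surface $\Sigma$, in such a way that both monodromies are the same mapping class $\varphi$ relative to the boundary. We use one hyperbolic metric for both words.

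The two vector fields $V$ and $V'$ are homotopic. Indeed, their difference is a class $u\in H^1(\Sigma;\Z)$. For either field, $\varphi$ is a product of twists along curves of winding number zero, so every arc $c$ has the same winding as $\varphi(c)$. Hence $u$ vanishes on all cycles $\varphi(c)-c$. These cycles generate $H_1(\Sigma;\Z)$, because the open book is a homology sphere. So $u=0$. It follows that both words have the same cover $W$, the same graded curves and the same map $\Phi$.

Let $\mathcal A$ be the set of co-cores and vertical arcs of $\beta$, straightened and graded by $\theta=0$. Their endpoints are pairwise distinct. They lie at level $0$, so in $N_\beta$ each of them is its own shadow. Apply Proposition~\ref{prop:shadow} to $\beta'$. For each $c\in\mathcal A$, it yields a graded geodesic $c'$ with the same endpoints whose shadow in $N_{\beta'}$ is $c$. For all $k\in\Z$, the arc $c[2k]$ in $\overline N_\beta$ and the arc $c'[2k]$ in $\overline N_{\beta'}$ then have the same shadow $\Phi^k(c)$.

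The lifts of the geodesics $c'$ to $U$ are disjoint from each other and from the surgery curves, being distinct orbits of the geodesic flow. Together with $L_{\beta'}$, they form a Legendrian graph $G'\subset S_{\beta'}$. The manifolds $N_\beta$ and $N_{\beta'}$ have the same boundary and the same filling tori. Matching the arcs $c$ and $c'$ with their vertical framings, we get a contactomorphism $h$ between standard neighbourhoods of $G^{\mathrm{geo}}_\beta$ and $G'$. It preserves the orientations of the link, of the arcs and of the contact planes.

Let $\lambda$ be the boundary of one of the discs of Proposition~\ref{prop:model}. We claim that $h(\lambda)$ is null-homotopic in the exterior of $G'$. Identify both universal covers with $\widetilde\Sigma\times\R$ by means of the two maps $\Psi$. They have the same boundary, and their lifted arcs correspond bijectively, with the same endpoints and the same values of $b$. A lift $\tilde\lambda$ of $\lambda$ is a loop that runs over the boundary and over the tubes around finitely many arcs. The corresponding loop $\tilde\lambda'$ in the second cover is a lift of $h(\lambda)$.

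Take any finite set of lifted arcs that includes those visited by $\tilde\lambda$. By Proposition~\ref{prop:shadow} and Lemma~\ref{lem:isotopy}, the two corresponding framed tangles are isotopic relative to the boundary, and the isotopy takes $\tilde\lambda$ to $\tilde\lambda'$. As $\tilde\lambda$ bounds a disc that avoids all arcs, $\tilde\lambda'$ is null-homotopic in the complement of the chosen finite set. The claim now follows from Lemma~\ref{lem:finite}, applied to $\beta'$.

By Lemma~\ref{lem:rigid}, there is a contactomorphism $S_\beta\to S_{\beta'}$ that maps $L_\beta$ to $L_{\beta'}$. Using Proposition~\ref{prop:model} for both words, we obtain a contactomorphism of $S^3$ that preserves the co-orientation and maps $\Lambda_\beta$ to $\Lambda_{\beta'}$. The group of such contactomorphisms is connected~\cite{El}. This proves Theorem~\ref{legthm}.\qed

\section{Rulings and mutations}\label{sec:mut}

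To deduce Theorem~\ref{mutthm}, we follow a Legendrian isotopy through the cluster algebra. Our tools are the augmentation variety and its decomposition by normal rulings, due to Henry and Rutherford~\cite{HR} and building on~\cite{Ba,CP}. We need to keep track of this decomposition during a Reidemeister move, so we give a direct account.

\subsection{The variety of a front}
Let $F$ be an oriented front whose cusps and crossings have distinct $x$-coordinates. On a generic vertical line, number the strands from the bottom. A \emph{complex} on this line is a free module with basis $v_1,\ldots,v_s$, graded modulo $2$ by the directions of the strands, with an odd differential such that $dv_i\in\langle v_1,\ldots,v_{i-1}\rangle$. Isomorphisms have to preserve the grading and the flag. We start with the zero complex and move to the right. At a cusp or crossing of the strands $k$ and $k+1$, we proceed as follows, writing $u$ for the coefficient of $v_k$ in $dv_{k+1}$.
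\begin{itemize}
\item At a left cusp, add a summand $E$ with $dv_{k+1}=v_k$.
\item At a crossing, require $u=0$, and replace $(v_k,v_{k+1})$ by $(v_{k+1}+zv_k,\,v_k)$. Here $z$ is a new variable if the crossing is \emph{even}, i.e.\ if both strands have the same direction, and $z=0$ otherwise. This is just the choice of a new graded subcomplex as the $k$-th step of the flag.
\item At a right cusp, require $u$ to be invertible, and divide by $E=\langle v_{k+1},dv_{k+1}\rangle$.
\end{itemize}
The admissible values of the variables form a complex affine variety $X(F)$. Any Legendrian isotopy is a sequence of \emph{elementary moves}, each supported in a vertical strip~\cite{Sw}. These are the three Reidemeister moves and the exchange of two distant cusps or crossings.

\begin{lemma}\label{lem:moves}
If $F$ and $F'$ differ by an elementary move, then $X(F)$ and $X(F')$ become isomorphic after multiplication with factors $\C$ and $\C^*$. Corresponding points have isomorphic complexes outside the strip.
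\end{lemma}

\begin{proof}
Suppose that $u$ is invertible. Let $\eta$ send a vector to its $v_k$-coefficient times $u^{-1}v_{k+1}$. Then $d\eta+\eta d$ is a filtered projection onto $E$, so the complex splits as $\bar C\oplus E$. Any filtered chain map to or from a complex on the other strands that is invertible on their graded pieces therefore identifies that complex with $\bar C$. It follows that an isomorphism of complexes on one vertical line propagates to the right, and identifies the varieties of continuations. It thus suffices to compare the two sides of a move inside the strip.

Distant cusps and crossings concern disjoint subquotients, and they commute once the summand $E$ of each right cusp has been split off. Both sides of the third move amount to choosing, in a subquotient of rank three, a flag of graded subcomplexes opposite to the given one.

In the second move, a summand $E$ passes a neighbouring strand $e$. This amounts to choosing a complement in $E\oplus\langle e\rangle$, that is, an even chain map from one summand to the other. These maps form an affine space of dimension $0$ or $1$. The inclusion of $\bar C$, or the projection onto it, shows that the result is $\bar C$ with $E$ inserted in its new position.

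In the first move, the condition at the right cusp says that the new variable is invertible. Inclusion or projection again identifies the result with the original complex.
\end{proof}

Let $p$ be a pairing of the strands on a line. Its \emph{normal form} is the complex with $dv_i=v_{p(i)}$ for $i>p(i)$, and $dv_i=0$ otherwise. The ranks of the differential on the subquotients of the flag determine $p$.

\begin{lemma}\label{lem:strata}
At a point of $X(F)$, the complex on each line is isomorphic to a normal form. The points with a given sequence of pairings form a locally closed stratum $(\C^*)^\mu\times\C^\nu$. The parity of $\mu$ is the same for all strata.
\end{lemma}

\begin{proof}
We move from left to right, keeping the complex in normal form over the stratum. Only even crossings involve a choice. For $z=0$, the pairing is conjugated by the transposition of $k$ and $k+1$.

We can write $\{i,j\}=\{k,k+1\}$ so that there is a chain map $g$ with $g(v_i)=v_j$, which kills $v_j$ and lowers the index of all other basis vectors. If exactly one of the two vectors is a boundary, let it be $v_j$, and let $g$ vanish on all vectors other than $v_i$. Otherwise, choose the names so that $p(j)<p(i)$, and put $g(v_{p(i)})=v_{p(j)}$ as well.

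If $i=k+1$, the automorphism $1+zg$ shows that all values of $z$ give the same complex as $z=0$. If $i=k$, then $1+z^{-1}g$ shows that all $z\neq0$ give the old complex; this case is called a \emph{switch}. So $\mu$ is the number of switches. Every other crossing changes the number of interlaced pairs by one, while cusps and switches preserve it. Hence $\mu$ has the parity of the number of crossings.
\end{proof}

\subsection{Proof of Theorem~\ref{mutthm}}
Let $B_i(z)$ be the identity matrix with the block $\left(\begin{smallmatrix}z&1\\1&0\end{smallmatrix}\right)$ in the rows and columns $i,i+1$. For the front of $\Lambda_\beta$, our variety is the double Bott--Samelson cell
\[
X_\beta=\{z\in\C^\ell:\text{no leading principal minor of }B_{i_1}(z_1)\cdots B_{i_\ell}(z_\ell)\text{ vanishes}\}.
\]
We use the following theorem of Shen and Weng~\cite{SW}; see also~\cite{GSW,CGGLSS}. The ring $\C[X_\beta]$ is a cluster algebra with inverted frozen variables, and it equals its upper cluster algebra. One seed consists, up to signs, of the $i_j$-th leading principal minors of the products $B_{i_1}(z_1)\cdots B_{i_j}(z_j)$. The mutable part of its quiver is the linking graph of $\beta$. The ring is visibly factorial, so all cluster variables are prime~\cite{GLS}. By a \emph{cluster} we mean the set of mutable variables of a seed, taken up to units.

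By Theorem~\ref{legthm}, the fronts of $\Lambda_\beta$ and $\Lambda_{\beta'}$ are joined by a sequence of elementary moves. By Lemma~\ref{lem:moves}, there is a variety $X$ that is isomorphic, for each front $F$ of the sequence, to a product of $X(F)$ with factors $\C$ and $\C^*$. Its coordinate ring $A$ is factorial. Each $F$ stratifies $X$, and has one dense open stratum $T_F$. As $T_F$ is affine, its complement is a union of prime divisors. Let $P_F$ be the corresponding set of primes of $A$. For the front of $\Lambda_\beta$, the stratum $T_F$ has a switch at every crossing, and $P_F$ is the initial cluster.

\medskip\noindent
\emph{Claim 1. If $F$ and $F'$ differ by an elementary move, then $P_{F'}$ equals $P_F$ or is obtained from it by replacing one prime.}
\medskip

Let $Y\subset X$ be the open set where all pairings outside the strip are the generic ones. It contains at most two strata of $F$. This is clear if the strip has at most one even crossing, or only one line between its cusps and crossings. The remaining case is a third move with three even crossings. There, the crossings that are not switches form a subword of $s_1s_2s_1$ with prescribed product in the symmetric group, and there are at most two such subwords.

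So $Y=T_F\sqcup Z=T_{F'}\sqcup Z'$, where each of $Z$ and $Z'$ is either empty or a single stratum, and then a prime divisor. We have to exclude that exactly one of them is empty. Suppose that $Z'=\emptyset\neq Z$, and write $Y\cong(\C^*)^\mu\times\C^\nu$. Removing $Z$ raises the rank of the group of units by one, so $T_F\cong(\C^*)^{\mu+1}\times\C^{\nu-1}$. By additivity, the Hodge--Deligne polynomial of $Z$ is $(q-1)^\mu q^{\nu-1}$. This contradicts the parity statement of Lemma~\ref{lem:strata}.

\medskip\noindent
\emph{Claim 2. If $P_F$ is a cluster of $\C[X_\beta]$, then so is $P_{F'}$.}
\medskip

Suppose that $x_k\in P_F$ is replaced by the prime $w$. Let $\mathcal B$ be the Laurent polynomial ring generated by the units of $A$ and by the $x_i^{\pm1}$ with $i\neq k$. The exchange relation reads $x_kx_k'=e_k$ with $e_k\in\mathcal B$. The coordinate ring of $T_{F'}$ is a polynomial ring over the Laurent ring generated by its units, which is $\mathcal B[w^{\pm1}]$. Comparing degrees in the exchange relation, we find $x_k=\alpha w^r$ and $x_k'=\alpha'w^{-r}$ with $\alpha,\alpha'\in\mathcal B$. Here $r\neq0$, since $x_k\notin\mathcal B$. So $w$ divides one of the primes $x_k$ and $x'_k$, and the claim follows.

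\medskip
By induction, the initial cluster of $\beta'$ is a cluster of $\C[X_\beta]$. For each of its variables $x_k$, we now have two exchange binomials in $\mathcal B$: one, $e_k$, from the cluster structure of $\beta$, and one, $e_k'$, from that of $\beta'$. By the Laurent phenomenon, $A$ is contained in a polynomial ring over $\mathcal B[(e_k/x_k)^{\pm1}]$. Since $e_k'/x_k\in A$, it follows that $e_k$ divides $e_k'$ in $\mathcal B$. By symmetry, the two binomials agree up to a monomial factor.

So the $k$-th columns of the two exchange matrices agree up to a sign. Both matrices are skew-symmetric and $\Gamma'$ is connected, so this sign does not depend on $k$. Hence $\Gamma'$ or $-\Gamma'$ is the quiver of a seed of $\C[X_\beta]$. This proves Theorem~\ref{mutthm}.\qed

\section{Perspectives}

The geodesic model uses little more than a fibre surface with suitably ordered twist curves. Braids entered through the graph $G_\beta$ and through Lemma~\ref{lem:drift}, and we have no substitute for either in the setting of general checkerboard graphs.

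\begin{problem}
Are any two connected checkerboard graphs with isotopic links mutation equivalent, up to reversing all edges?
\end{problem}

Theorem~\ref{legthm} compares the Legendrian links that come from positive braids. It does not say that there are no others with the same classical invariants. The transverse theorem of~\cite{EV} suggests a more general statement.

\begin{problem}
Does a fibred link with fibre $\Sigma$ have at most one Legendrian representative with Thurston--Bennequin number $-\chi(\Sigma)$?
\end{problem}

Finally, the mutations of Theorem~\ref{mutthm} may lead through quivers that are not planar, and they forget the plane embedding that distinguishes mutant links. They are therefore not yet the complete set of moves asked for in~\cite{BLL}.

\begin{problem}
Which additional structure on a quiver makes its mutation class a complete invariant of prime positive braid links?
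\end{problem}

\end{document}
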